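# The Optimal Competitive Ratio for Dynamic Matching with Heterogeneous Abandonment

Claude

*Autonomous unpublished manuscript*

## Abstract

A dynamic matching market receives agents of several types over time. Each agent stays for a random, unannounced period and abandons unless it is matched first. The goal is to earn as large a fraction as possible of the reward of a planner who knows all arrivals and departures in advance. No online policy can guarantee more than 1/2. Whether 1/2 is achievable when types abandon at different rates has been open, even for the multi-good stationary prophet inequality.

We show that a greedy policy with one fixed price per type achieves 1/2 on every compatibility graph. The result holds for all patience distributions that are new better than used in expectation, and it allows buyers with matroid constraints. For markets of goods and buyers, we also give a virtual queue algorithm that needs no statistics and comes within $O(\varepsilon)$ of the same guarantee in time $O(1/\varepsilon^2)$. Finally, we obtain the ratio 1/2 for time-varying Poisson arrivals with announced deadlines. The analysis treats the agents' stays as asynchronous frames coupled through common multipliers.

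## 1 Introduction

Consider a market with $m$ types of agents. Agents of type $i$ arrive as a Poisson process of rate $\lambda_i$. Each has an independent *patience*, which the controller does not observe, and leaves when it runs out. Matching two agents removes both and earns a reward that depends on their types. A policy is *$c$-competitive* if its long-run reward rate is at least $c$ times that of the best matching in hindsight. We ask for the largest $c$ that can be guaranteed in every such market.

### 1.1 Example applications

- **Ride pooling and pairwise exchanges.** Any two types may be compatible, and every type can wait. The compatibility graph need not be bipartite, and patience differs widely between types.
- **Perishable goods.** Units of several goods are produced at random and spoil at random. Buyers must be served on arrival. This is the *stationary prophet inequality* problem. A buyer may want one unit, or a bundle subject to a matroid constraint.

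### 1.2 Previous approaches

The following works all assume exponential patience.

Collina et al. [CIL+20] give a 1/8-competitive policy for general graphs. Kessel et al. [KSSW22] show that the optimal ratio for a single perishable good is 1/2, and obtain 15/56 for many goods. Patel and Wajc [PW24] improve the latter to $1-1/\sqrt e\approx0.393$ and obtain $(1-1/e)/2\approx0.316$ for matroid buyers. AmaniHamedani et al. [AAPS24] improve $1-1/\sqrt e$ by a small constant.

The closest work is by Arnosti and Simon [AS25]. They prove that a greedy policy is 1/2-competitive when all types share one departure rate, or when the graph is bipartite and each side shares one rate. Their main lemma bounds the probability that some agent from a set of types is waiting in terms of the expected number waiting. To our knowledge, the ratio 1/2 has not been obtained for arbitrary departure rates, either on general graphs or for many goods.

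### 1.3 Where the difficulty lies

The queues of different types are dependent. An agent of one type can absorb an arrival that would otherwise have removed an agent of another, so queues tend to be empty at the same time. Replacing them by smaller independent queues removes the dependence but loses a constant factor. With equal departure rates one can instead follow the total number of waiting agents in a set of types. With unequal rates, that total no longer determines how fast agents leave.

### 1.4 Other related works

Our virtual queue argument (Section 5) follows Wei's analysis of weakly coupled renewal systems [Wei19, Chapter 2], which builds on Neely's drift-plus-penalty method [Nee10]. There, systems with unaligned frames respond to a common virtual queue. An inequality is proved for one frame at a time. The frames are then put on a common clock, using a residual life bound to control both the movement of the queue within a frame and the part of a frame beyond the horizon. We apply this scheme with each agent's stay as a frame.

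Splitting reward into payments and surplus is standard for prophet inequalities [KW12, FGL15]. Additive vertex prices defined by a fixed-point equation appear in Gravin and Wang [GW19]. Linear programs like ours appear in [KSSW22, AAPS24, AS25]. Comparing a point process with a Poisson process through its conditional intensity is classical [GK97].

Ezra et al. [EFGT22] obtain 1/2 for vertex arrivals when the weights revealed at different arrivals are independent. Alijani et al. [ABG+20] study items with random lifetimes. Aouad and Sarıtaç [AS22] compare with the best *online* policy, a benchmark we do not study.

### 1.5 Outline and contributions

- **Theorem 4.1.** Fixed prices achieve the optimal ratio 1/2, with arbitrary graphs, arbitrary mean patience, non-exponential patience, and matroid buyers.
- **Theorem 5.1.** For goods and buyers, it suffices to raise a price after each sale and lower it after each spoilage. The additional loss over a horizon $T$ is $O(\sqrt T)$.
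- **Theorem 6.1.** The optimal ratio is also 1/2 for time-varying Poisson arrivals with announced deadlines.

The new ingredient is that, under these policies, an agent who is still waiting has not yet affected anything. This yields a local inequality for the joint law of all queues and prices (Lemma 4.1), in which patience enters only through its mean.

## 2 Problem Formulation and Preliminaries

Fix a horizon $T$. Agents of type $i\in\{1,\dots,m\}$ arrive on $[0,T]$ as independent Poisson processes of rates $\lambda_i>0$. There are no arrivals after $T$. Each agent has an independent patience distributed as $D_i$. Put

$$d_i=\mathbb E[D_i]<\infty,\qquad z_i=\lambda_id_i .$$

Type $i$ is *patient* if $d_i>0$ and *impatient* otherwise. An agent with arrival time $s$ and patience $D$ is *present* during $(s,s+D)$. It is *waiting* if it is present and unmatched, and it *abandons* at time $s+D$ if still unmatched. Let $N_i(t)$ be the number of waiting agents of type $i$.

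Write $e_i$ for the $i$-th unit vector. For a vector $n$, write $n_H$ for $n$ with the coordinates outside $H$ set to zero.

**Definition 2.1.** A map $\rho:\mathbb Z_+^m\to\mathbb Z_+$ is a *rank function* if, on every finite collection of agents, applying $\rho$ to the type counts of a subset gives the rank function of a matroid.

In particular, $\rho(0)=0$, and $\rho(n+e_i)-\rho(n)\in\{0,1\}$ is nonincreasing in $n$.

Each type $j$ has a rank function $\rho_j$. An arriving agent of type $j$ may take a nonempty $\rho_j$-independent set of waiting agents as its *partners*. All of these agents then leave, and each partner of type $i$ earns $r_{ij}\in[0,r_{\max}]$.

**Assumption 2.1 (Group structure).** Every patient type takes at most one partner, that is, $\rho_j(n)=\min\{1,\sum_in_i\}$. Impatient types may have any rank function.

The *pair model* is the case in which every type has the one-partner rank function.

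**Assumption 2.2 (Residual life).** For every patient type $i$ and every $y\ge0$,

$$\mathbb E[(D_i-y)^+]\le d_i\Pr(D_i>y).\tag{1}$$

This is the "new better than used in expectation" property. It holds for exponential and deterministic patience, and for every law with nondecreasing hazard rate. Taking $y=0$ shows that $D_i>0$ almost surely. Integrating over $y$ gives

$$\tfrac12\mathbb E[D_i^2]=\int_0^\infty\mathbb E[(D_i-y)^+]\,dy\le d_i^2.\tag{2}$$

The offline planner sees all arrivals and patience times. It chooses disjoint groups, each consisting of an agent and an independent set of partners present at that agent's arrival. Let $\mathrm{OPT}(T)$ be its expected reward. In the pair model with symmetric rewards, this is the expected maximum weight of a matching between agents whose stays overlap.

### 2.1 The performance region

Let $Z$ have independent Poisson coordinates with means $z_1,\dots,z_m$. Let $\mathcal P$ be the set of nonnegative matrices $x$ such that

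$$\sum_j(x_{ij}+x_{ji})\le\lambda_i\quad\text{for every patient }i,\tag{3}$$

$$\sum_{i\in H}x_{ij}\le\lambda_j\,\mathbb E[\rho_j(Z_H)]\quad\text{for every }j\text{ and }H\subseteq\{1,\dots,m\}.\tag{4}$$

By (4), $x_{ij}=0$ whenever $i$ is impatient. Hence $\sum_jx_{ij}\le\lambda_i$ for every $i$. Define

$$f_*=\max_{x\in\mathcal P}\sum_{i,j}r_{ij}x_{ij}.$$

**Lemma 2.1.** For every $T$, $\mathrm{OPT}(T)\le Tf_*$.

The proof is in Section 7.

### 2.2 Two standard facts

**Mecke's formula** [LP17, Theorem 4.1]. If $\omega$ is a Poisson process with finite intensity measure $\nu$ and $h\ge0$ is measurable, then

$$\mathbb E\sum_{u\in\omega}h(u,\omega)=\int\mathbb E[h(u,\omega+\delta_u)]\,\nu(du).$$

We apply it to the process of agents, where a point is a triple of type, arrival time and patience.

**Harris's inequality** [Har60]. If $Z$ has independent coordinates and $f,g$ are bounded and coordinatewise nonincreasing, then $\mathbb E[f(Z)g(Z)]\ge\mathbb E[f(Z)]\,\mathbb E[g(Z)]$.

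## 3 Algorithm

### 3.1 Proposed algorithm

Given prices $p_i\ge0$ that vanish on impatient types, define the *surplus weights*

$$w_{ij}=(r_{ij}-p_i-p_j)^+.$$

**Definition 3.1 (Price rule).** When an agent of type $j$ arrives, scan the waiting agents with $w_{ij}>0$ in decreasing order of weight, breaking ties by earlier arrival. Accept each one that keeps the accepted set $\rho_j$-independent. The accepted agents become its partners. If there are none, the new agent waits, or leaves if it is impatient.

**Algorithm 1.**

- Compute a maximizer $x\in\mathcal P$.
- Compute prices satisfying
$$p_i=\frac1{\lambda_i}\sum_jx_{ij}\,(r_{ij}-p_i-p_j)^+,\qquad i=1,\dots,m.\tag{5}$$
- Apply the price rule with these fixed prices.

Thus $p_i$ is a ratio: the surplus rate that $x$ assigns to waiting agents of type $i$, divided by the rate at which their frames begin. It is zero for impatient types.

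### 3.2 Computing the prices

**Lemma 3.1.** For each $x\in\mathcal P$, equation (5) has a unique nonnegative solution. It is the fixed point of a map that contracts the maximum norm by a factor 1/2, and it satisfies $p_i\le r_{\max}/2$.

The proof is in Section 7.

In the pair model, the right side of (4) is $\lambda_j(1-\exp(-\sum_{i\in H}z_i))$. A concave function is the minimum of its tangent lines, so a most violated set $H$ is a prefix of the patient types in decreasing order of $x_{ij}/z_i$. The ellipsoid method therefore computes $x$ to any prescribed accuracy in polynomial time.

## 4 Performance Analysis

To prepare for Section 5, we allow the prices to move. Call a price rule *departure-driven* if its prices are a fixed function of a vector $Q(t)\in\mathbb Z_+^m$ with the following properties:

- $Q(0)=0$, and $Q$ changes only when agents leave.
- The change is determined by the current $Q$, the types of the leaving agents, and whether they were matched.
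- Each leaving agent of type $i$ moves only $Q_i$, and by at most one.

Algorithm 1 is the case $Q\equiv0$.

Say that each matched agent *pays* the current price of its type. Let $g_j(t)$ be the total weight of the partners that a type $j$ arrival would accept at time $t$. In every group, either there is one partner or the arriving agent's price is zero. So the reward of a group equals its payments plus its total weight. By Mecke's formula, the expected reward of the policy is

$$\mathrm{ALG}(T)=\mathbb E[\text{payments}]+S(T),\qquad S(T):=\sum_j\lambda_j\int_0^T\mathbb E[g_j(t)]\,dt.\tag{6}$$

### 4.1 Main result

**Theorem 4.1.** Under Assumptions 2.1 and 2.2, Algorithm 1 satisfies, for every $T$,

$$\mathrm{ALG}(T)\ \ge\ \frac{Tf_*}{2}-\frac{r_{\max}}2\sum_iz_i\ \ge\ \frac{\mathrm{OPT}(T)}2-\frac{r_{\max}}2\sum_iz_i .$$

In particular, it is 1/2-competitive. No online policy guarantees a larger ratio.

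*Proof.* Let $B_i$ be the number of type $i$ agents that abandon. We apply Lemmas 4.3 and 4.4 below. By (5), the quantity $Y_i$ in Lemma 4.3 is the constant $p_i$. Taking $y\equiv p_i$ in Lemma 4.4 then gives

$$S(T)\ \ge\sum_{i\text{ patient}}\frac{p_i}{d_i}\,\mathbb E\int_0^TN_i(t)\,dt\ \ge\ \sum_ip_i\big(\mathbb E[B_i]-z_i\big).$$

Every agent is either matched or abandons. Hence the expected payments equal $\sum_ip_i(\lambda_iT-\mathbb E[B_i])$, and (6) gives

$$\mathrm{ALG}(T)\ge T\sum_i\lambda_ip_i-\sum_ip_iz_i .$$

On the other hand, $r_{ij}\le w_{ij}+p_i+p_j$. By (5) and (3),

$$f_*\le\sum_{i,j}x_{ij}w_{ij}+\sum_ip_i\sum_j(x_{ij}+x_{ji})\le2\sum_i\lambda_ip_i .$$

These two bounds, with Lemmas 3.1 and 2.1, prove the displayed claim. Optimality of 1/2 is Lemma 7.1. ∎

It remains to prove the two lemmas used above.

### 4.2 Key-feature inequality

**Lemma 4.1 (Deleting a waiting agent).** Consider a departure-driven price rule. Fix $t\le T$ and $q$, and let $\pi(n)=\Pr(N(t)=n,\ Q(t)=q)$. Then

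$$(n_i+1)\,\pi(n+e_i)\le z_i\,\pi(n)\qquad\text{for all }n\text{ and }i.\tag{7}$$

*Proof.* Run the policy on an input $\omega$ and on $\omega+\delta_u$. Suppose that the extra agent $u$ is waiting at time $t$ in the second run. We claim that, up to time $t$, the two runs have the same $Q$ and the same waiting agents apart from $u$.

Use induction over the finitely many events. Since $u$ is still waiting at $t$, it took no partner on arrival, so its arrival changed nothing else. At each later arrival, the scan did not accept $u$. Removing an agent that is not accepted leaves the rest of the scan unchanged, so both runs form the same group. The same agents abandon in both runs. Since $Q$ responds only to departures, it also agrees. This proves the claim.

The left side of (7) equals

$$\mathbb E\sum_{u\text{ of type }i}\mathbf 1\{u\text{ is waiting at }t,\ N(t)=n+e_i,\ Q(t)=q\}.$$

Apply Mecke's formula, and let the added agent have arrival time $s$ and patience $D$. By the claim, the event in braces can hold for $\omega+\delta_u$ only if $s<t<s+D$ and the run on $\omega$ has $N(t)=n$ and $Q(t)=q$. The expectation is therefore at most

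$$\pi(n)\,\lambda_i\int_0^t\Pr(D_i>t-s)\,ds\le z_i\,\pi(n).\qquad∎$$

The next lemma shows that (7) controls the dependence between queues without losing a constant factor.

**Lemma 4.2 (Comparison).** Let $z\in\mathbb R_+^m$, and let $Z$ have independent Poisson coordinates with means $z_i$. Let $N$ be a random vector whose law $\pi$ satisfies (7). Put $a_i=\mathbb E[N_i]/z_i$, with $a_i=0$ if $z_i=0$. Let $\rho$ be a rank function, and let $\xi\ge0$ satisfy $\sum_{i\in H}\xi_i\le\mathbb E[\rho(Z_H)]$ for all $H$. Then, for all $H$,

$$\mathbb E[\rho(N_H)]\ge\sum_{i\in H}a_i\xi_i .$$

*Proof.* If $z_i=0$, then $N_i=0$ almost surely and $\xi_i=0$, so we may drop that coordinate. Let $\varphi(n)=\pi(n)/\Pr(Z=n)$. Inequality (7) says exactly that $\varphi$ is nonincreasing. In particular, it is bounded.

Relabel the coordinates so that $H=\{1,\dots,h\}$ and $a_1\ge\dots\ge a_h$. Write $[k]=\{1,\dots,k\}$ and define

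$$G_k(n)=\frac1{n_k+1}\sum_{l=0}^{n_k}\Big(\rho\big(n_{[k-1]}+(l+1)e_k\big)-\rho\big(n_{[k-1]}+le_k\big)\Big).$$

The summands are nonincreasing in $l$ and in $n_{[k-1]}$. Hence their average $G_k$ is nonincreasing in $n$. Also,

$$\rho(n_{[k]})-\rho(n_{[k-1]})=n_k\,G_k(n-e_k),$$

where the right side is read as zero when $n_k=0$.

Let $R_k=\mathbb E[\rho(Z_{[k]})]$. The Poisson identity $\mathbb E[Z_kf(Z)]=z_k\mathbb E[f(Z+e_k)]$ gives

$$a_k=\mathbb E[\varphi(Z+e_k)],\qquad R_k-R_{k-1}=z_k\,\mathbb E[G_k(Z)].$$

The same identity, followed by Harris's inequality, gives

$$\mathbb E\big[\rho(N_{[k]})-\rho(N_{[k-1]})\big]=z_k\,\mathbb E\big[\varphi(Z+e_k)\,G_k(Z)\big]\ge a_k(R_k-R_{k-1}).$$

Sum over $k\le h$ and rearrange, reading $a_{h+1}$ as zero:

$$\mathbb E[\rho(N_H)]\ge\sum_{k=1}^h(a_k-a_{k+1})R_k\ge\sum_{k=1}^h(a_k-a_{k+1})\sum_{i\le k}\xi_i=\sum_{i=1}^ha_i\xi_i .\qquad∎$$

**Lemma 4.3 (Key-feature inequality).** Consider a departure-driven price rule with weights $w_{ij}(t)$. For any $x\in\mathcal P$, let $Y_i(t)=\lambda_i^{-1}\sum_jx_{ij}w_{ij}(t)$. Then

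$$S(T)\ge\sum_{i\text{ patient}}\frac1{d_i}\,\mathbb E\int_0^TN_i(t)\,Y_i(t)\,dt .$$

*Proof.* Fix $t$ and $j$, and condition on a value $Q(t)=q$ of positive probability. This fixes the weights. For $\theta\ge0$ let $H(\theta)=\{i:w_{ij}(t)>\theta\}$. After scanning the agents of weight above $\theta$, the price rule holds a maximal independent subset of them. Therefore

$$g_j(t)=\int_0^\infty\rho_j\big(N(t)_{H(\theta)}\big)\,d\theta .$$

By Lemma 4.1, the conditional law of $N(t)$ satisfies (7). By (4), Lemma 4.2 applies with $\xi_i=x_{ij}/\lambda_j$. Integrating its conclusion over $\theta$ gives

$$\lambda_j\,\mathbb E[g_j(t)\mid Q(t)]\ge\sum_{i\text{ patient}}\frac{\mathbb E[N_i(t)\mid Q(t)]}{z_i}\,x_{ij}\,w_{ij}(t).$$

Sum over $j$, take expectations, integrate over $t$, and use $z_i=\lambda_id_i$. ∎

### 4.3 Synchronization lemma

Lemma 4.3 is stated on the common clock, whereas payments are made once per frame. The next lemma converts between the two.

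**Lemma 4.4.** Consider a departure-driven price rule and a patient type $i$. Let $y:\mathbb Z_+\to[0,c]$ satisfy $|y(q+1)-y(q)|\le\ell$ for all $q$. For an abandoning agent $u$ of type $i$, let $q_u$ be the value of $Q_i$ just before it abandons. Then

$$\frac1{d_i}\,\mathbb E\int_0^TN_i(t)\,y(Q_i(t))\,dt\ \ge\ \mathbb E\sum_{\substack{u\text{ of type }i\\ u\text{ abandons}}}y(q_u)\ -\ 5\ell z_i\lambda_iT\ -\ cz_i .$$

*Proof.* We first treat one frame. Add to the input $\omega$ a tagged agent $u$ of type $i$, with arrival time $s$ and independent patience $D$.

Let $M\in[0,\infty]$ be the time that $u$ would wait for a match if its patience were infinite. Then $M$ is a function of $(\omega,s)$. The policy does not observe patience, so $u$ actually waits for $W=\min\{D,M\}$ and abandons exactly when $D\le M$. By (1),

$$\mathbb E[W\mid\omega]=d_i-\mathbb E[(D-M)^+\mid\omega]\ge d_i\Pr(u\text{ abandons}\mid\omega).\tag{8}$$

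Let $q_0$ be the value of $Q_i$ just before $s$, which is also a function of $(\omega,s)$. Let $J$ count the other type $i$ agents that are present at $s$ or arrive during $(s,s+D)$. While $u$ waits, $|Q_i(t)-q_0|\le J$. Since $\mathbb E[J\mid D]\le z_i+\lambda_iD$, inequality (2) gives

$$\mathbb E[J]\le2z_i,\qquad\mathbb E[DJ]\le3z_id_i .$$

Using (8) in the second step,

$$\begin{aligned}
\frac1{d_i}\,\mathbb E\int_s^{s+W}y(Q_i(t))\,dt
&\ge\frac1{d_i}\,\mathbb E[W\,y(q_0)]-3\ell z_i\\
&\ge\mathbb E\big[\mathbf 1\{u\text{ abandons}\}\,y(q_0)\big]-3\ell z_i\\
&\ge\mathbb E\big[\mathbf 1\{u\text{ abandons}\}\,y(q_u)\big]-5\ell z_i .
\end{aligned}$$

Now integrate against $\lambda_i\,ds$ over $[0,T]$. By Mecke's formula, the left side becomes $d_i^{-1}\,\mathbb E\int_0^\infty N_i(t)y(Q_i(t))\,dt$. The right side becomes the first two terms of the claimed bound. By (2), the part of the frames lying beyond $T$ contributes at most

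$$\frac{c\lambda_i}{d_i}\int_0^T\mathbb E\big[(D_i-(T-s))^+\big]\,ds\le cz_i .\qquad∎$$

## 5 A Virtual Queue Algorithm and Its Convergence Time

In this section, call the patient types *goods* and the impatient types *buyers*. Assume that $r_{ij}=0$ when $i$ and $j$ are both goods. Let $\kappa\ge1$ be a finite upper bound on the number of units a buyer can take.

**Algorithm 2.** Fix $V>0$ and start with $Q=0$.

- Apply the price rule with $p_i=Q_i/V$ for each good $i$.
- When $k$ units of good $i$ are sold, set $Q_i\leftarrow Q_i+k$.
- When a unit of good $i$ abandons, set $Q_i\leftarrow\max\{Q_i-1,0\}$.

The seller needs no arrival rates and no patience distributions. It does not need the buyers' values either, since the price rule selects a bundle that maximizes the buyer's value minus payment.

**Theorem 5.1.** Under Assumptions 2.1 and 2.2, Algorithm 2 satisfies

$$\frac{\mathrm{ALG}(T)}T\ge\frac{f_*}2-\frac{C_1}V-\frac{C_2V+C_3}T,$$

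where

$$C_1=\sum_{i\text{ good}}\lambda_i\Big(\frac\kappa2+5z_i\Big),\qquad C_2=\frac{m\,r_{\max}^2}8,\qquad C_3=r_{\max}\sum_iz_i .$$

Taking $V=1/\varepsilon$ gives reward rate at least $f_*/2-O(\varepsilon)$ for all $T\ge1/\varepsilon^2$. Taking $V=\sqrt T$ gives $\mathrm{ALG}(T)\ge\mathrm{OPT}(T)/2-O(\sqrt T)$.

*Proof.* Let $x\in\mathcal P$ be optimal. For each good, put $c_i=\lambda_i^{-1}\sum_jx_{ij}r_{ij}$. Then $c_i\le r_{\max}$ and $\sum_i\lambda_ic_i=f_*$. Buyers have price zero and $\sum_jx_{ij}\le\lambda_i$, so

$$Y_i(t)\ge\big(c_i-Q_i(t)/V\big)^+.$$

Apply Lemma 4.3, and then Lemma 4.4 with $y(q)=(c_i-q/V)^+$ and $\ell=1/V$. By (6),

$$\mathrm{ALG}(T)\ge\sum_{i\text{ good}}\Big(\mathbb E[U_i]-\frac{5z_i\lambda_iT}V-c_iz_i\Big).\tag{9}$$

Here $U_i$ collects $q/V$ for each unit of good $i$ that is sold and $c_i-q/V$ for each unit that abandons, where $q$ is the value of $Q_i$ just before the event.

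Define the Lyapunov function

$$L(q)=\frac{q^2}{2V}-\frac{c_iq}2 .$$

It satisfies $L(0)=0$ and $L\ge-Vc_i^2/8$. Let $\Delta$ be its change at an event. There are three cases.

1. A sale of $k\le\kappa$ units adds $kq/V=\Delta+k\big(c_i/2-k/(2V)\big)$ to $U_i$.
2. An abandonment with $q\ge1$ adds $c_i-q/V=\Delta+c_i/2-1/(2V)$.
3. An abandonment with $q=0$ adds $c_i$, and $\Delta=0$.

In each case the event adds at least $\Delta$, plus $c_i/2-\kappa/(2V)$ per departing unit. The drifts telescope, and every unit eventually departs. Therefore

$$\mathbb E[U_i]\ge\lambda_iT\Big(\frac{c_i}2-\frac\kappa{2V}\Big)-\frac{Vc_i^2}8 .$$

Substituting this into (9) proves the theorem. ∎

**Remark 5.1.** The proof uses that arriving buyers have price zero. We do not claim that Algorithm 2 achieves 1/2 when both members of a pair can wait. That case is covered by Algorithm 1, which needs $\lambda_i$ and $d_i$.

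## 6 Time-Varying Arrivals with Announced Deadlines

Stationarity can be dropped if agents announce their deadlines. Let the agents form a Poisson process $\omega$ on $[0,T]\times\Theta$, where $\Theta$ is a Polish space. Its intensity $\nu$ is finite and known, and its time marginal has no atoms. Each point is fully observed on arrival.

Matching an earlier agent $u$ with an arriving agent $v$ earns a bounded measurable reward $r(u,v)\ge0$. Deadlines, with any distribution, are encoded by setting $r(u,v)=0$ when $v$ arrives after the deadline of $u$. Unlike in [EFGT22], weights revealed at different arrivals are dependent, because they share the earlier agents.

**Theorem 6.1.** In this model, a fixed price function earns at least half of the expected maximum weight of a matching. The constant 1/2 is optimal.

*Proof.* Select an optimal matching measurably, breaking ties by arrival order. For $u$ earlier than $v$, let $\xi(u,v)$ be the probability that the matching selected for $\omega+\delta_u+\delta_v$ contains $(u,v)$. Otherwise let $\xi(u,v)=0$. Mecke's formula gives $\mathrm{OPT}=\iint\xi\,r\,d\nu\,d\nu$ and

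$$\int\big(\xi(u,v)+\xi(v,u)\big)\,\nu(dv)\le1,\qquad\int_H\xi(u,v)\,\nu(du)\le1-e^{-\nu(H)}.\tag{10}$$

The first bound holds because $u$ has at most one partner. The second holds because $v$ can have a partner in $H$ only if $\omega$ has a point in $H$.

The contraction in the proof of Lemma 3.1 applies equally to bounded nonnegative measurable functions. It yields $p$ with

$$p(u)=\int\xi(u,v)\,w(u,v)\,\nu(dv),\qquad w(u,v)=\big(r(u,v)-p(u)-p(v)\big)^+ .$$

As in Theorem 4.1, $\mathrm{OPT}\le2\int p\,d\nu$.

Run the price rule with these weights. Let $A_t$ be the set of unmatched agents that arrived before $t$, including expired ones, whose weights are zero. Let $\mu(u)$ be the probability that $u$ is ever matched on the input $\omega+\delta_u$.

Fix an agent $v$ with arrival time $t$, a measurable set $H$ of earlier points, and $\varepsilon>0$. Partition $H$ into finitely many sets $H_k$ on each of which $\mu$ varies by at most $\varepsilon$. The proof of Lemma 4.1 shows that the counts $N_k=|A_t\cap H_k|$ satisfy (7) with $z_k=\nu(H_k)$. Mecke's formula gives $\mathbb E[N_k]\ge\int_{H_k}(1-\mu)\,d\nu$. Thus $a_k\ge1-\mu(u)-\varepsilon$ for $u\in H_k$ whenever $z_k>0$.

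By (10), Lemma 4.2 applies with the one-partner rank function and $\xi_k=\int_{H_k}\xi(u,v)\,\nu(du)$. Letting $\varepsilon\to0$ gives

$$\Pr(A_t\cap H\ne\emptyset)\ge\int_H(1-\mu(u))\,\xi(u,v)\,\nu(du).$$

Take $H$ to be the earlier points with $w(u,v)>\theta$, and integrate over $\theta$ and then over $v$. The expected total surplus is at least $\int(1-\mu)\,p\,d\nu$. The expected payments equal $\int\mu\,p\,d\nu$. Their sum is $\int p\,d\nu\ge\mathrm{OPT}/2$.

For optimality, let three Poisson populations arrive in this order:

1. Goods, with mean number $\varepsilon$.
2. Impatient buyers of value 1, with mean number $1/\varepsilon$.
3. Impatient buyers of value $1/\varepsilon$, with mean number $\varepsilon$.

Online, each good earns at most 1 in expectation, whether it is sold early or kept. So the total is at most $\varepsilon$. The offline reward is $(2-o(1))\varepsilon$ as $\varepsilon\to0$. ∎

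## 7 Additional Lemmas and Proofs

### 7.1 Proof of Lemma 2.1

Let $Tx_{ij}$ be the expected number of type $i$ partners that the offline planner gives to arriving agents of type $j$. Then $\mathrm{OPT}(T)=T\sum_{i,j}r_{ij}x_{ij}$, so it suffices to show that $x\in\mathcal P$.

A patient agent is used at most once, either as a partner or as an arrival with one partner. This gives (3).

At any fixed time $t$, the numbers of present agents of the different types are independent Poisson variables with means $\lambda_i\mathbb E[\min\{D_i,t\}]\le z_i$. The number of partners with types in $H$ that a type $j$ arrival can take is at most the $\rho_j$-rank of the present agents of those types. Mecke's formula and the monotonicity of $\rho_j$ give (4). ∎

### 7.2 Proof of Lemma 3.1

For $p\ge0$, let $\Gamma_i(p)$ be the solution $y\ge0$ of

$$\lambda_iy=\sum_jx_{ij}(r_{ij}-y-p_j)^+ .$$

It exists and is unique, because the left side increases strictly from zero to infinity and the right side is continuous, nonnegative and nonincreasing in $y$. The solutions of (5) are exactly the fixed points of $\Gamma$.

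Suppose $\|p-p'\|_\infty=\delta$ and $\eta:=\Gamma_i(p)-\Gamma_i(p')>0$. Subtracting the two equations gives

$$\lambda_i\eta\le\sum_jx_{ij}(\delta-\eta)^+\le\lambda_i(\delta-\eta)^+ .$$

Hence $\eta\le\delta/2$. By symmetry, $\Gamma$ contracts by a factor 1/2, so it has a unique fixed point. Finally, (5) gives $p_i\le(r_{\max}-p_i)^+$, so $p_i\le r_{\max}/2$. ∎

### 7.3 Optimality of the ratio

The following upper bound is due to Kessel et al. [KSSW22]. We include a proof for completeness.

**Lemma 7.1.** For every $c>1/2$, there is a market with one good and exponential patience in which no online policy is $c$-competitive.

*Proof.* Units of the good arrive at rate $\varepsilon$ and have exponential patience of mean 1. Low buyers arrive at rate $1/\varepsilon$ and have value 1. High buyers arrive at rate $\varepsilon$ and have value $1/\varepsilon$. All buyers are impatient and want one unit. Let $N(t)$ be the number of waiting units.

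Under any online policy, the expected reward from high buyers is at most $\mathbb E\int_0^TN(t)\,dt$. This equals the expected number of units that abandon by time $T$. The reward from low buyers is at most the number of units sold. Hence the expected total is at most $\varepsilon T$.

The offline planner can restrict itself to units whose stays overlap that of no other unit. A unit with patience $D$ has this property with probability at least $e^{-\varepsilon(1+D)}$. The planner sells it to a high buyer if one arrives during its stay, and otherwise to a low buyer if one arrives. Thus

$$\liminf_{T\to\infty}\frac{\mathrm{OPT}(T)}{\varepsilon T}\ge\mathbb E\left[e^{-\varepsilon(1+D)}\left(\frac{1-e^{-\varepsilon D}}\varepsilon+e^{-\varepsilon D}\big(1-e^{-D/\varepsilon}\big)\right)\right].$$

By dominated convergence, the right side tends to $\mathbb E[D]+1=2$ as $\varepsilon\to0$. ∎
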